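\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bd}{\mathbf d}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Nm}{\mathrm{Nm}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thrm}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[The Euler characteristic of $\cA_g$]{Symplectic lattices with an automorphism and the Euler characteristic of $\cA_g$}
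\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Euler characteristic of the moduli space $\cA_g$ of principally polarized abelian varieties is asymptotic to $2\prod_{i=1}^g\zeta(1-2i)$, and we obtain its asymptotic expansion to all orders. The main step is a bound, uniform in the rank, for the mass of the unimodular symplectic lattices with an automorphism of finite order. It follows that the total Betti number of $\cA_g$ is at least $\exp(g^2\log g-O(g^2))$. We also find the leading term for all local systems and level structures, and for the intersection cohomology of the Satake compactification.
\end{abstract}

\maketitle

\section*{Introduction}

In this article we determine the behaviour for large $g$ of the integer
\[
e(\cA_g)=\sum_i(-1)^i\dim H^i(\cA_g,\Q)=\sum_i(-1)^i\dim H^i(\Sp_{2g}(\Z),\Q),
\]
where $\cA_g$ is the moduli space of complex principally polarized abelian varieties of dimension $g$. Our main result is a complete asymptotic expansion.

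As a first application, the cohomology of $\cA_g$ grows at least like $g^{g^2(1+o(1))}$. As a second, we obtain a limit multiplicity formula for discrete series in which the level is one and the rank tends to infinity. We first describe the background and then state the results.

\subsection{Overview}
The orbifold Euler characteristic of $\cA_g$ was computed by Harder \cite{Ha71} from Siegel's volume formula. It is the rational number
\[
\chi_g=\zeta(-1)\zeta(-3)\cdots\zeta(1-2g).
\]
This number alone gives no lower bound for the Betti numbers. By a formula of Brown \cite{Br82}, $e(\cA_g)$ is a sum with one term for each conjugacy class of elements of finite order in $\Sp_{2g}(\Z)$, and $\chi_g$ is only the term of the identity. The terms have both signs. The problem is to decide whether the non-central classes are negligible.

The same problem has been solved for three neighbouring families of groups, with different answers. For mapping class groups, Harer and Zagier \cite{HZ86} showed that the ratio of the ordinary to the orbifold Euler characteristic tends to $1$. For $\mathrm{Out}(F_n)$, Borinsky and Vogtmann \cite{BV23} showed that it tends to $e^{-1/4}$. For $\GL_n(\Z)$ with $n>10$, both numbers vanish \cite{Ho05}.

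To our knowledge the symplectic case has remained open. Ta\"{\i}bi \cite{Ta17} gave an algorithm for the terms of Brown's formula, which yields $e(\cA_g)$ for small $g$; see \cite{HT18}. For large $g$, Brown, Chan, Galatius and Payne \cite{BCGP} proved lower bounds exponential in $g$ for certain Betti numbers. General bounds for orbital integrals, such as those in \cite{ST16}, have constants that depend on the group, so they do not apply when $g$ grows. The earlier work closest to ours in spirit is that of Bannai \cite{Ba90}, who showed that positive definite unimodular lattices with an automorphism other than $\pm1$ carry a vanishing proportion of the mass. Here each lattice must be counted once for every automorphism, and the automorphism groups are infinite.

\subsection{Main results}
We sort the elements of finite order by the corank $2s$ of their fixed lattice. For fixed $s$, their total contribution is $P_s(g-s)\chi_{g-s}$, where $P_s(h)$ is a rational linear combination of the functions $N^{2h}$ with $1\le N\le 2^s$ (Theorem~\ref{thm:stab}). The definition is \eqref{eq:P}, and the first cases are
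\[
P_0(h)=1,\qquad P_1(h)=\frac54-\frac{4^h}{6}.
\]

\begin{thrm}[Theorem~\ref{thm:exp}]\label{A}
For every fixed $S\ge1$, as $g\to\infty$,
\[
e(\cA_g)=2\sum_{s=0}^{S-1}P_s(g-s)\,\chi_{g-s}+O_S\big(4^{Sg}|\chi_{g-S}|\big).
\]
In particular $e(\cA_g)\sim2\chi_g$, and more precisely
\[
e(\cA_g)=2\chi_g+\Big(\frac52-\frac{4^g}{12}\Big)\chi_{g-1}+O\big(16^g|\chi_{g-2}|\big).
\]
\end{thrm}

The difficulty lies in the range where $s$ grows with $g$. There one has no classification of the conjugacy classes. We bound their total contribution in absolute value without classifying them (Theorem~\ref{thm:tail}). Since no cancellation is used, arbitrary coefficients are allowed.

\begin{thrm}[Theorem~\ref{thm:coeff}]\label{B}
There are numbers $\varepsilon_g\sim (4\pi)^{2g}/(24\,(2g-1)!)$ with the following property. Let $\Gamma\subseteq\Sp_{2g}(\Z)$ have finite index, let $Z=\Gamma\cap\{\pm1\}$, and let $V$ be a finite dimensional complex representation of $\Gamma$. Then
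\[
\Big|\sum_i(-1)^i\dim H^i(\Gamma,V)-|Z|\,\chi(\Gamma)\dim V^Z\Big|\le\varepsilon_g\,|\chi(\Gamma)|\dim V,
\]
where $\chi(\Gamma)=[\Sp_{2g}(\Z):\Gamma]\,\chi_g$.
\end{thrm}

Let $\overline{\cA}_g$ be the Satake compactification, and let $V_\lambda$ be the irreducible representation of $\Sp_{2g}(\C)$ of highest weight $\lambda$.

\begin{thrm}[Theorem~\ref{thm:IH}]\label{C}
The Euler characteristic of $IH^*(\overline{\cA}_g,V_\lambda)$ is asymptotic to $2\chi_g\dim V_\lambda$ as $g\to\infty$, uniformly in all $\lambda$ with $|\lambda|$ even.
\end{thrm}

Our constants are effective but large, so the results say nothing about small $g$. They give no upper bounds for the Betti numbers of $\cA_g$.

\subsection{The organization}
Section~\ref{sec:rec} collects the known facts that we use. In Section~\ref{sec:stab} we compute the contribution of the classes of a given corank. In Section~\ref{sec:tail} we prove the uniform estimate. In Section~\ref{sec:app} we deduce Theorems~\ref{A}--\ref{C}.

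\section{Recollections on Euler characteristics and lattices}\label{sec:rec}

This section fixes notation, and everything in it is known. Throughout, $C$ denotes an absolute constant whose value may change from one occurrence to the next.

\subsection{Euler characteristics of arithmetic groups}
Let $\Gamma$ be an arithmetic group and $V$ a finite dimensional complex representation of it. We write $e(\Gamma,V)=\sum(-1)^i\dim H^i(\Gamma,V)$. The orbifold Euler characteristic is $\chi(\Gamma)=e(\Gamma',\C)/[\Gamma:\Gamma']$, for any torsion-free subgroup $\Gamma'$ of finite index. It is multiplicative in direct products. If $\Gamma$ acts on a finite set $Y$, then
\begin{equation}\label{eq:orb}
\sum_{y\in\Gamma\backslash Y}\chi(\Gamma_y)=|Y|\,\chi(\Gamma),
\end{equation}
and the same holds with $|\chi|$ in place of $\chi$.

Brown's formula (\cite{Br82}; see also \cite{Ho05}) states that
\begin{equation}\label{eq:Brown}
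e(\Gamma,V)=\sum_{[\gamma]}\chi(Z(\gamma))\,\mathrm{tr}(\gamma^{-1}|V).
\end{equation}
The sum is over the finitely many conjugacy classes of elements of finite order, which we call torsion classes, and $Z(\gamma)$ is the centralizer in $\Gamma$. We set
\[
w(\Gamma)=\sum_{[\gamma]}|\chi(Z(\gamma))|,
\]
so that $|e(\Gamma,V)|\le w(\Gamma)\dim V$.

By \cite{Ha71} we have $\chi(\Sp_{2g}(\Z))=\chi_g$, with $\chi_0=1$. Recall that
\[
\zeta(1-2i)=(-1)^i\,\frac{2\,\zeta(2i)\,(2i-1)!}{(2\pi)^{2i}}.
\]
For $1\le i\le g$ we have $g^{2i-1}e^{-g}\le(2i-1)!\le(2g)^{2i-1}$. Hence, for $0\le h\le g$,
\begin{equation}\label{eq:size}
|\chi_h|\le(2g)^{h^2},\qquad
(4\pi^2e)^{-g(g-h)}\,g^{g^2-h^2}\le\Big|\frac{\chi_g}{\chi_h}\Big|\le(2g)^{g^2-h^2}.
\end{equation}
In particular $\log|\chi_g|=g^2\log g+O(g^2)$. The sign of $\chi_g$ is $(-1)^{\bd}$, where $\bd=g(g+1)/2=\dim_\C\cA_g$.

\subsection{Marked lattices}\label{sec:marked}
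A \emph{symplectic lattice} is a free $\Z$-module $M$ of finite rank with a non-degenerate $\Z$-valued alternating form. Let $M^\#$ be the dual lattice and $D_M=M^\#/M$. The group $D_M$ carries a non-degenerate alternating form with values in $\Q/\Z$, whose isometry group we denote by $\Sp(D_M)$. We call $M$ unimodular if $D_M=0$, and we set
\[
d(M)=|D_M|^{1/2},\qquad k_p(M)=\tfrac12\dim_{\mathbb F_p}D_M/pD_M .
\]
By the theory of elementary divisors, $M$ is an orthogonal sum of rescaled unimodular planes. It is determined up to isometry by its rank and the abelian group $D_M$.

A \emph{marked lattice} is a pair $(M,\gamma)$, where $\gamma$ is an isometry of $M$ of finite order. Torsion classes of $\Sp_{2g}(\Z)$ correspond to isomorphism classes of unimodular marked lattices $(L,\gamma)$ of rank $2g$, and $Z(\gamma)=\Aut(L,\gamma)$.

We use the classical gluing construction. Let $K$ be a primitive non-degenerate sublattice of a unimodular lattice $L$, and let $M=K^\perp$. Then $L/(K\oplus M)$ is the graph of an anti-isometry $D_M\to D_K$. Conversely, every anti-isometry $D_M\to D_K$ defines a unimodular overlattice of $K\oplus M$ in which $K$ and $M$ are primitive.

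\subsection{Gram matrices and volumes}\label{sec:gram}
We compute volumes by Siegel's method. Let $G$ be a general linear group over a local field, or over a quadratic \'etale algebra over such a field. Let it act by change of basis on a space of non-degenerate alternating or skew-Hermitian matrices. Fix a Haar measure on $G$ and an invariant measure $\mu$ on that space.

The stabilizer of each matrix then carries a quotient measure. These measures correspond under conjugation, since $G$ is unimodular. So the isometry group of every form acquires a Haar measure. Suppose that the field is non-archimedean, let $G_0\subset G$ be the group of invertible integral matrices, and let $\Omega$ be the $G_0$-orbit formed by the Gram matrices of a lattice $N$. Then
\begin{equation}\label{eq:gram}
\vol(\Aut N)\cdot\mu(\Omega)=\vol(G_0).
\end{equation}

\section{Formula for the torsion classes of given corank}\label{sec:stab}

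In this section we sum $\chi(Z(\gamma))$ over the torsion classes whose fixed lattice has corank $2s$, and show that the result depends on $g$ in an elementary way.

\subsection{The formula}
Let $\cE_s$ be the set of isomorphism classes of marked lattices $(M,\delta)$ of rank $2s$ such that $1$ is not an eigenvalue of $\delta$ and $(1-\delta)M^\#\subseteq M$. For such a lattice,
\begin{equation}\label{eq:dbound}
d(M)^2\le\det(1-\delta)\le4^s .
\end{equation}
So there are finitely many possibilities for $M$. Each $\Aut(M)$ has finitely many torsion classes, and therefore $\cE_s$ is finite. For an integer $h\ge0$ we define
\begin{equation}\label{eq:P}
\begin{split}
c_M(h)&=d(M)^{2h+1}\prod_p\ \prod_{j=0}^{k_p(M)-1}(1-p^{2j-2h}),\\
P_s(h)&=\sum_{(M,\delta)\in\cE_s}\chi(\Aut(M,\delta))\,c_M(h).
\end{split}
\end{equation}
Note that $c_M(h)=0$ if $k_p(M)>h$ for some $p$, and $c_M(h)>0$ otherwise. Let $P_s^+(h)$ be the same sum with $|\chi|$ in place of $\chi$.

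\begin{thm}\label{thm:stab}
Let $g=h+s$. Summing over the torsion classes of $\Sp_{2g}(\Z)$ whose fixed lattice has rank $2h$, we have
\[
\sum\chi(Z(\gamma))=P_s(h)\,\chi_h,\qquad\sum|\chi(Z(\gamma))|=P^+_s(h)\,|\chi_h| .
\]
\end{thm}

\begin{rem}\label{rem:shape}
Since $p^{k_p(M)}$ divides $d(M)$, both $P_s$ and $P_s^+$ are rational linear combinations of the functions $N^{2h}$ with $1\le N\le2^s$. The equality $d(M)=2^s$ in \eqref{eq:dbound} holds only for $\delta=-1$ and $M=2M^\#$. Hence $P_s(h)\sim2^s\chi_s\,4^{sh}$ as $h\to\infty$.
\end{rem}

\begin{rem}\label{rem:P1}
Let $s=1$. The elements of $\cE_1$ with $d(M)=1$ are the non-identity torsion classes of $\mathrm{SL}_2(\Z)$. These are the class of $-1$, with $\chi=-\frac1{12}$, two classes with $\chi=\frac14$, and four classes with $\chi=\frac16$. The only other element has $d(M)=2$, $\delta=-1$ and $c_M(h)=2(4^h-1)$. Therefore
\[
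P_1(h)=\frac54-\frac{4^h}6,\qquad P_1^+(h)=\frac{13}{12}+\frac{4^h}6 .
\]
\end{rem}

\subsection{Toward a proof: alternating counting}
The next lemma is a form of the known volume formula for paramodular groups. The count of matrices in its proof is that of \cite[Section 3]{BKLPR}.

\begin{lem}\label{lem:para}
If $K$ is a symplectic lattice of rank $2h$, then
\[
|\Sp(D_K)|\,\chi(\Aut K)=c_K(h)\,\chi_h .
\]
\end{lem}

\begin{proof}
Choose a unimodular lattice $\Lambda$ in $K\otimes\Q$. For a prime $p$, let $\Omega_p$ and $\Omega_p^0$ be the sets of Gram matrices of $K_p^\#$ and $\Lambda_p$. We use the invariant measure $\mu=|\mathrm{Pf}(x)|_p^{1-2h}dx$, where $dx$ gives volume $1$ to the integral alternating matrices. Strong approximation and \eqref{eq:gram} give
\[
\frac{\chi(\Aut K)}{\chi_h}=\prod_p\frac{\vol(\Aut\Lambda_p)}{\vol(\Aut K_p)}=\prod_p\frac{\mu(\Omega_p)}{\mu(\Omega^0_p)} .
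\]

Fix $p$. Let $D$ be the $p$-part of $D_K$, and write $|D|=d^2$ and $k=k_p(K)$. Modulo integral matrices, the elements of $\Omega_p$ are the pullbacks of the form on $D$ along surjections $\Z_p^{2h}\to D$. There are
\[
d^{4h}\prod_{i=2h-2k+1}^{2h}(1-p^{-i})
\]
such surjections, and $\GL_{2h}(\Z_p)$ permutes them transitively. Two of them give the same pullback exactly when they differ by an element of $\Sp(D)$.

One of the resulting cosets contains $\mathrm{diag}(x_0,0)$, where $x_0$ has size $2k$ and $x_0^{-1}$ has entries in $p\Z_p$. Let $y=(y_{ij})$ be an integral alternating matrix in the same block form. Then $x_0+y_{11}$ has the same elementary divisors as $x_0$, and its Schur complement in $\mathrm{diag}(x_0,0)+y$ is congruent to $y_{22}$ modulo $p$. So $\mathrm{diag}(x_0,0)+y$ lies in $\Omega_p$ if and only if $y_{22}$ is invertible. This has probability $\prod_{i=1}^{h-k}(1-p^{1-2i})$.

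Since $|\mathrm{Pf}(x)|_p=d$ on $\Omega_p$, we obtain
\[
\mu(\Omega_p)=\frac{d^{2h+1}}{|\Sp(D)|}\prod_{i=2h-2k+1}^{2h}(1-p^{-i})\prod_{i=1}^{h-k}(1-p^{1-2i}).
\]
Dividing by $\mu(\Omega_p^0)=\prod_{i=1}^h(1-p^{1-2i})$ and multiplying over $p$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}
Let $(L,\gamma)$ be a unimodular marked lattice whose fixed lattice $K$ has rank $2h$. Then $K$ is primitive, and it is non-degenerate because $\gamma$ is semisimple. Put $M=K^\perp$ and $\delta=\gamma|_M$. The gluing map $D_M\to D_K$ is equivariant, so $\delta$ acts trivially on $D_M$. Thus $(M,\delta)\in\cE_s$.

Conversely, fix $(M,\delta)\in\cE_s$. If some $k_p(M)$ exceeds $h$, there is no lattice $K$ of rank $2h$ with $D_K\cong D_M$, and $c_M(h)=0$. Otherwise there is exactly one such $K$ up to isometry. The set $Y$ of anti-isometries $D_M\to D_K$ is non-empty, since a rescaled unimodular plane is anti-isometric to itself. So $|Y|=|\Sp(D_K)|$.

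Every element of $Y$ defines a unimodular lattice stable under $1\oplus\delta$. The isomorphism classes of the marked lattices so obtained are the orbits of $\Aut(K)\times\Aut(M,\delta)$ on $Y$, and their automorphism groups are the stabilizers. By \eqref{eq:orb} and Lemma~\ref{lem:para}, they contribute
\[
|\Sp(D_K)|\,\chi(\Aut K)\,\chi(\Aut(M,\delta))=\chi(\Aut(M,\delta))\,c_M(h)\,\chi_h .
\]
The same holds for absolute values. Summing over $\cE_s$ finishes the proof. \qed

\section{The uniform estimate}\label{sec:tail}

In this section we bound the contribution of all non-central classes, with constants that are independent of $g$.

\subsection{The estimate}
Let $\gamma\in\Sp_{2g}(\Z)$ have finite order, and let $2h_+$ and $2h_-$ be the multiplicities of its eigenvalues $1$ and $-1$. The \emph{depth} of $\gamma$ is $g-\max(h_+,h_-)$. Only $\pm1$ have depth $0$. We set
\[
T_s(g)=\sum_{[\gamma]\text{ of depth }s}|\chi(Z(\gamma))| .
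\]

\begin{thm}\label{thm:tail}
There is an absolute constant $C$ such that, for all $1\le s\le g$,
\[
T_s(g)\le\Big(\frac{C}{\sqrt g}\Big)^{gs}|\chi_g| .
\]
\end{thm}

Let $\Phi_m$ be the $m$-th cyclotomic polynomial. For $a\ge1$ and $R\ge1$ we define
\[
\fm_m(a,R)=\sum|\chi(\Aut(N,\delta))| ,
\]
where the sum runs over the classes of marked lattices with characteristic polynomial $\Phi_m^a$ and $|D_N|\le R$. We first bound these masses. We then count the ways of gluing such lattices together.

For $m=1,2$ and $a=2h$, Lemma~\ref{lem:para} gives $|\chi(\Aut N)|\le d(N)^{2h+1}|\chi_h|$. There are at most $d$ abelian groups of order $d$, and hence at most $d$ lattices $N$ with $d(N)=d$. Therefore
\begin{equation}\label{eq:m12}
\fm_m(2h,R)\le R^{h+3/2}|\chi_h|\le R^{8a}|\chi_h|\qquad(m=1,2).
\end{equation}

\subsection{Toward a proof: Hermitian counting}

\begin{prop}\label{prop:herm}
Let $m\ge3$ and $n=a\varphi(m)$. Then
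\[
\fm_m(a,R)\le C^{n^2}R^{8a}\,a^{n^2/8}.
\]
\end{prop}

The point of the proof is that the local densities at the bad places need not be computed. We only need their sum over all genera, and this is bounded by the volume of a set of Gram matrices.

Let $\xi$ be a primitive $m$-th root of unity. Put $E=\Q(\xi)$, $\cO=\Z[\xi]$ and $\theta=\xi-\xi^{-1}$. Let $F$ be the maximal real subfield of $E$, of degree $f=\varphi(m)/2$, and let $\eta$ be the quadratic character of $E/F$. We write $\Nm$ for the norm from $E$ to $\Q$. The different $\fd$ of $E/\Q$ divides $m$. Since $m\le2\varphi(m)^2$ and $n=2fa$, we have
\begin{equation}\label{eq:absorb}
(2m)^{fa^2}\le C^{n^2}.
\end{equation}

A marked lattice $(N,\delta)$ with characteristic polynomial $\Phi_m^a$ is a projective $\cO$-module of rank $a$. Its form is $\mathrm{Tr}_{E/\Q}\circ\psi$ for a unique skew-Hermitian form $\psi$, and $\psi$ takes values in $\fd^{-1}$ on $N$. The group $\Aut(N,\delta)$ is the stabilizer of $N$ in $U(\Q)$, where $U$ is the unitary group of $\psi$, viewed as a group over $\Q$.

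Let $X$ be the $\Q$-vector space of skew-Hermitian matrices in $M_a(E)$, and let $\cX=X\cap M_a(\fd^{-1})$. Let $dy$ and $dx$ be the volume forms on $M_a(E)$ and $X$ defined by $\Z$-bases of $M_a(\cO)$ and $\cX$. At each place of $\Q$ we apply Section~\ref{sec:gram} with the invariant measures
\[
\frac{dy}{|\Nm\det y|^{a}}\qquad\text{and}\qquad\mu=\frac{dx}{|\Nm\det x|^{a/2}} .
\]
Since $\det(\theta x)\in F$, the function $\Nm\det x$ is a rational constant times the square of a polynomial over $\Q$. By the product formula, the resulting local measures on $U$ therefore define its Tamagawa measure, with the usual convergence factors $L_v(1,\eta)$.

Let $U_c\cong\mathrm U(a)^f$ be the stabilizer of a definite element of $X\otimes\R$. All non-degenerate elements of $X\otimes\C$ lie in one orbit of the complexified group. So the measures on $U(\R)$ and $U_c$ come from the same invariant form on $U(\C)$.

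\begin{lem}\label{lem:arch}
We have $\vol(U_c)^{-1}\le(2m)^{2fa^2}a^{n^2/8}$.
\end{lem}

\begin{proof}
First take $dy$ and $dx$ to be the Lebesgue measures in the real and imaginary parts of the independent entries. At one complex place, integrating $e^{-\mathrm{tr}\,yy^*}$ gives
\[
\pi^{a^2}=\vol(\mathrm U(a))\int_{z=z^*>0}e^{-\mathrm{tr}\,z}\,dz=\vol(\mathrm U(a))\;\pi^{a(a-1)/2}\prod_{i=1}^a(i-1)! .
\]
With these measures we thus have $\vol(U_c)^{-1}\le a^{fa^2/2}\le a^{n^2/8}$.

Our normalization multiplies this by the ratio of the Lebesgue covolumes of $M_a(\cO)$ and $\cX$. The discriminant of $E$ is at most $m^{2f}$ in absolute value. So $\cO$ has covolume at most $m^f$, and $\fd^{-1}$ has covolume at least $(2m)^{-f}$. Multiplication by $m\theta$ carries the purely imaginary elements of $\fd^{-1}$ into the ring of integers of $F$. So these also form a lattice of covolume at least $(2m)^{-f}$. The ratio is therefore at most $(2m)^{2fa^2}$.
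\end{proof}

For a finite place $v$ of $F$, let $q_v$ be the order of the residue field, and let $K_v$ be the isometry group of the completion $N_v$. The Tamagawa volume of $K_N=\prod_vK_v$ is given by
\begin{equation}\label{eq:volK}
\vol(K_N)^{-1}=L(1,\eta)\prod_v\big(L_v(1,\eta)\,\vol(K_v)\big)^{-1}.
\end{equation}
It depends only on the orbits $\Omega_v\subseteq\cX_v$ formed by the Gram matrices of the $N_v$.

\begin{lem}\label{lem:fin}
The sum of $\vol(K_N)^{-1}$ over all families $(\Omega_v)$ that arise from lattices with $|D_N|\le R$ is at most $C^{n^2}R^{8a}$.
\end{lem}

\begin{proof}
Put $r_v=|N_v^\#/N_v|$, so that $\prod r_v\le R$. Each $r_v$ is a power of $q_v$, so the family $(r_v)$ amounts to an ideal of $F$ of norm at most $R$. There are at most $R^2\zeta_F(2)\le2^fR^2$ such ideals. Fix one of them, and call $v$ bad if $v\mid m$ or $r_v>1$. The number of bad places is at most $f\log_2m+\log_2R$.

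At a place $v$ that is not bad, $E/F$ is unramified and $\Omega_v$ is the set of all invertible matrices in $\cX_v$. Then $\vol(K_v)=\prod_{i=1}^a(1-\eta(v)^iq_v^{-i})$. So these places together contribute at most $\prod_{i\ge2}\zeta(i)^f\le3^f$ to \eqref{eq:volK}.

Now let $v$ be bad. Since $\fd^{-1}\supseteq\cO$, the density of $\mu$ on $\Omega_v$ is at most $r_v^{a/2}$. We also have $L_v(1,\eta)^{-1}\le2$ and $\vol(\GL_a(\cO_v))\ge\prod_{i\ge1}(1-2^{-i})^2\ge\frac1{16}$. By \eqref{eq:gram},
\[
\big(L_v(1,\eta)\,\vol(K_v)\big)^{-1}\le32\,r_v^{a/2}\int_{\Omega_v}dx .
\]
Distinct orbits are disjoint subsets of $\cX_v$, which has volume $1$. So the sum of the left side over all choices of $\Omega_v$ is at most $32\,r_v^{a/2}$. The bad places together contribute at most $m^{5f}R^{5+a/2}$.

Finally, $L(1,\eta)$ is a product of $f$ values at $1$ of $L$-functions of non-trivial primitive Dirichlet characters of conductor at most $m$. Each has absolute value at most $2+\log m\le2m$. The whole sum is therefore at most $(12m^6)^fR^{7+a/2}$, and \eqref{eq:absorb} gives the lemma.
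\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:herm}]
By Harder's Gauss--Bonnet theorem and Hirzebruch proportionality (\cite{Ha71}, \cite[Section 3]{Se71}), an arithmetic subgroup $\Gamma$ of $U(\Q)$ satisfies
\[
|\chi(\Gamma)|=e(Y)\,\frac{\vol(\Gamma\backslash U(\R))}{\vol(U_c)},
\]
where $Y$ is the compact dual of the symmetric space of $U(\R)$. Here $Y$ is a product of $f$ Grassmannians of subspaces of $\C^a$, so $e(Y)\le2^{fa}$.

The Tamagawa number of $U$ is $2$ \cite{We82}. So the covolumes of the groups $\Aut(N,\delta)$, as $N$ runs over the classes in one genus, add up to $2/\vol(K_N)$. This genus therefore contributes at most
\[
2^{fa+1}\,\vol(U_c)^{-1}\,\vol(K_N)^{-1}
\]
to $\fm_m(a,R)$. By the Hasse principle for Hermitian forms, a genus is determined by its signatures and the family $(\Omega_v)$. There are at most $(a+1)^f$ signatures. The proposition now follows from Lemmas~\ref{lem:arch} and~\ref{lem:fin} and \eqref{eq:absorb}.
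\end{proof}

\subsection{Step 1 of the proof: gluing}
Fix a polynomial $\Phi=\prod_{m\in I}\Phi_m^{a_m}$, with all $a_m\ge1$, which is the characteristic polynomial of an element of depth $s$ in $\Sp_{2g}(\Z)$. For $m\in I$ put
\[
n_m=a_m\varphi(m),\qquad R_m=\prod_{m'\in I,\ m'\ne m}|\mathrm{Res}(\Phi_m,\Phi_{m'})|^{a_{m'}} .
\]
Each resultant is a non-zero integer. Two roots of unity differ by at most $2$, so $R_m^{a_m}\le2^{n_m(2g-n_m)}$. Moreover $\sum n_m(2g-n_m)\le4g^2-4(g-s)^2\le8gs$. Hence
\begin{equation}\label{eq:res}
\prod_{m\in I}R_m^{a_m}\le2^{8gs}.
\end{equation}

\begin{prop}\label{prop:glue}
Summing over the torsion classes with characteristic polynomial $\Phi$, we have
\[
\sum|\chi(Z(\gamma))|\le\prod_{m\in I}R_m^{2a_m}\,\fm_m(a_m,R_m).
\]
\end{prop}

\begin{proof}
Let $(L,\gamma)$ be unimodular with characteristic polynomial $\Phi$. The space $L\otimes\Q$ is the orthogonal sum of the spaces $W_m=\ker\Phi_m(\gamma)$. Put $N_m=L\cap W_m$, and let $N_m^\perp$ be its orthogonal complement in $L$. By gluing, $D_{N_m}$ is an equivariant quotient of $(N_m^\perp)^\#$, and it is killed by $\Phi_m(\gamma)$. Hence
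\[
|D_{N_m}|\le|\det(\Phi_m(\gamma)\,|\,W_m^\perp)|=R_m .
\]

Now fix marked lattices $N_m$ with characteristic polynomials $\Phi_m^{a_m}$ and with $|D_{N_m}|\le R_m$. Put $W_m=N_m\otimes\Q$, and let $\gamma$ be the sum of the markings. Let $Y$ be the set of $\gamma$-stable unimodular lattices $L\subset\bigoplus W_m$ with $L\cap W_m=N_m$ for all $m$. The product of the groups $\Aut(N_m,\gamma)$ acts on $Y$. Its orbits are the torsion classes with the given pieces $N_m$, and its stabilizers are their centralizers. By \eqref{eq:orb}, it suffices to prove that $|Y|\le\prod R_m^{2a_m}$.

Write $W_{<m}=\bigoplus_{m'<m}W_{m'}$, and for $L\in Y$ put
\[
L_{<m}=L\cap W_{<m},\qquad L_{\le m}=L\cap(W_{<m}\oplus W_m).
\]
We count the possibilities for $L_{\le m}$ when $L_{<m}$ is known.

Let $Q$ be the projection of $L_{\le m}$ to $W_m$. It is a $\gamma$-stable lattice with $N_m\subseteq Q\subseteq N_m^\#$. It is projective of rank $a_m$ over the Dedekind ring $\Z[T]/(\Phi_m)$, so its finite quotient $Q/N_m$ is generated by $a_m$ elements over that ring. Hence there are at most $|D_{N_m}|^{a_m}\le R_m^{a_m}$ choices for $Q$.

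Given $Q$, the lattice $L_{\le m}$ is determined by an equivariant homomorphism
\[
u:Q/N_m\longrightarrow W_{<m}/L_{<m},
\]
namely $L_{\le m}=\{x+y\mid y\in Q,\ x\in u(y)\}$. The image of $u$ lies in the kernel of $\Phi_m(\gamma)$ on $W_{<m}/L_{<m}$. This kernel has order $|\det(\Phi_m(\gamma)\,|\,W_{<m})|\le R_m$. Since $u$ is determined by the images of $a_m$ generators, there are at most $R_m^{a_m}$ choices for it. Taking the product over $m$ proves the bound for $|Y|$.
\end{proof}

\subsection{Step 2 of the proof: comparison with $\chi_g$}
The map $\gamma\mapsto-\gamma$ preserves centralizers and depth. At the cost of a factor $2$, we may therefore assume $h_+\ge h_-$. Write $g=h_++h_-+t$, so that $s=h_-+t$ and $\sum_{m\ge3}n_m=2t$.

For $m\ge3$ we have $a_m\le g$, and $\sum_{m\ge3}n_m^2\le4t^2\le4gs$. By Propositions~\ref{prop:herm} and~\ref{prop:glue}, together with \eqref{eq:m12} and \eqref{eq:res}, the classes with characteristic polynomial $\Phi$ contribute at most
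\[
C^{gs}\,|\chi_{h_+}|\,|\chi_{h_-}|\,g^{t^2/2}
\]
to $T_s(g)$. By \eqref{eq:size}, this is at most $C^{gs}g^{-b}|\chi_g|$, where
\[
b=g^2-h_+^2-h_-^2-\tfrac12t^2=2h_+h_-+2t(h_++h_-)+\tfrac12t^2 .
\]
Since $h_-\le h_+$, we have
\[
\tfrac12gs=\tfrac12\big(h_+h_-+h_-^2+th_++2th_-+t^2\big)\le b .
\]

It remains to count the polynomials $\Phi$. Each is $(T-1)^{2g-2s}$ times a monic integral polynomial of degree $2s$ whose coefficients are at most $4^s$ in absolute value. So there are at most $C^{s^2}\le C^{gs}$ of them. This completes the proof of Theorem~\ref{thm:tail}. \qed

\section{The Euler characteristics of $\cA_g$ and $\overline{\cA}_g$}\label{sec:app}

In this section we combine the exact formula for small depth with the uniform estimate for large depth.

\subsection{The asymptotic expansion}
Let $s<g/2$. A torsion class has depth $s$ exactly when $h_+=g-s$ or $h_-=g-s$. These two cases exclude each other and are exchanged by $\gamma\mapsto-\gamma$. So Theorem~\ref{thm:stab} gives
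\begin{equation}\label{eq:depth}
\sum_{[\gamma]\text{ of depth }s}\chi(Z(\gamma))=2P_s(g-s)\chi_{g-s},\qquad T_s(g)=2P_s^+(g-s)|\chi_{g-s}| .
\end{equation}

\begin{lem}\label{lem:rest}
For fixed $S\ge1$ we have $\sum_{s\ge S}T_s(g)=O_S(4^{Sg}|\chi_{g-S}|)$.
\end{lem}

\begin{proof}
Let $g>10S$. For $S\le s<5S$, \eqref{eq:depth} and Remark~\ref{rem:shape} give $T_s(g)=O_S(4^{sg}|\chi_{g-s}|)$. This is $O_S(4^{Sg}|\chi_{g-S}|)$, because $4^g/|\zeta(1-2(g-j))|\to0$ for fixed $j$.

For large $g$, Theorem~\ref{thm:tail} bounds the sum over $s\ge5S$ by $2(C/\sqrt g)^{5Sg}|\chi_g|$. By \eqref{eq:size} we have $|\chi_g|\le(2g)^{2Sg}|\chi_{g-S}|$. So this part of the sum is $o(|\chi_{g-S}|)$.
\end{proof}

\begin{thm}\label{thm:exp}
For fixed $S\ge1$,
\[
e(\cA_g)=2\sum_{s=0}^{S-1}P_s(g-s)\chi_{g-s}+O_S(4^{Sg}|\chi_{g-S}|).
\]
\end{thm}

\begin{proof}
Apply \eqref{eq:Brown} to the trivial representation. Use \eqref{eq:depth} for the depths $s<S$, and Lemma~\ref{lem:rest} for the others.
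\end{proof}

By Remark~\ref{rem:shape} and the theorem for $S+1$, the order of the error term cannot be improved.

\begin{cor}
For large $g$, the sign of $e(\cA_g)$ is $(-1)^{\bd}$, and
\[
\sum_{i\equiv\bd\ (\mathrm{mod}\ 2)}\dim H^i(\cA_g,\Q)\ge(2+o(1))|\chi_g|=\exp\big(g^2\log g+O(g^2)\big).
\]
For $g\equiv1,2\pmod4$ this is a lower bound for the cohomology of odd degree.
\end{cor}

\subsection{Local systems and level structures}
We put $\varepsilon_g=|\chi_g|^{-1}\sum_{s\ge1}T_s(g)$.

\begin{thm}\label{thm:coeff}
We have $\varepsilon_g\sim(4\pi)^{2g}/(24\,(2g-1)!)$. For $\Gamma$, $Z$ and $V$ as in Theorem~\ref{B},
\[
\big|e(\Gamma,V)-|Z|\,\chi(\Gamma)\dim V^Z\big|\le\varepsilon_g\,|\chi(\Gamma)|\dim V .
\]
\end{thm}

\begin{proof}
By \eqref{eq:depth}, Remark~\ref{rem:P1} and Lemma~\ref{lem:rest} with $S=2$, we have $\sum_{s\ge1}T_s(g)\sim4^g|\chi_{g-1}|/12$. Dividing by $|\chi_g|=|\zeta(1-2g)\chi_{g-1}|$ gives the first claim.

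Let $V'$ be the representation of $\Sp_{2g}(\Z)$ induced from $V$. By Shapiro's lemma, $e(\Gamma,V)=e(\Sp_{2g}(\Z),V')$. In \eqref{eq:Brown} for $V'$, the classes $\pm1$ contribute $|Z|\chi(\Gamma)\dim V^Z$. The others contribute at most $\varepsilon_g|\chi_g|\dim V'$ in absolute value.
\end{proof}

\subsection{Intersection cohomology}
Let $Ie_g(\lambda)$ be the Euler characteristic of $IH^*(\overline{\cA}_g,V_\lambda)$.

\begin{thm}\label{thm:IH}
As $g\to\infty$, uniformly in all $\lambda$ with $|\lambda|$ even,
\[
Ie_g(\lambda)=2\chi_g\dim V_\lambda\cdot\big(1+O((C/g)^g)\big).
\]
\end{thm}

\begin{proof}
We use weighted cohomology \cite{GHM94}. The reductive Borel--Serre compactification of $\cA_g$ has one stratum $X_P$ for each standard parabolic subgroup $P$ of $\Sp_{2g}$. The stratum is the quotient of a contractible symmetric space by the integral points of the Levi factor,
\[
\Gamma_P=\GL_{s_1}(\Z)\times\dots\times\GL_{s_k}(\Z)\times\Sp_{2(g-s)}(\Z),\qquad s=s_1+\dots+s_k .
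\]
The middle weighted complex on this compactification has hypercohomology $IH^*(\overline{\cA}_g,V_\lambda)$. On the open stratum it is $V_\lambda$. On $X_P$, its cohomology sheaves are attached to subrepresentations of $H^*(\mathfrak n_P,V_\lambda)$, where $\mathfrak n_P$ is the nilradical of $P$. These facts are proved in \cite{GHM94} for neat subgroups. We apply them to a neat normal subgroup of $\Sp_{2g}(\Z)$ and take invariants.

Thus $Ie_g(\lambda)$ is a sum of compactly supported Euler characteristics over the strata. By Poincar\'e duality, the open stratum contributes $e(\Sp_{2g}(\Z),V_\lambda)$, which is estimated by Theorem~\ref{thm:coeff}. By Poincar\'e duality and \eqref{eq:Brown}, a boundary stratum contributes at most $w(\Gamma_P)\,2^{\dim\mathfrak n_P}\dim V_\lambda$ in absolute value.

The function $w$ is multiplicative in products. For $n>10$, every element of finite order in $\GL_n(\Z)$ has $\chi(Z(\gamma))=0$ \cite{Ho05}. So $w(\GL_n(\Z))\le C$ for all $n$. Also $w(\Sp_{2h}(\Z))\le C|\chi_h|$ for all $h$, by Theorem~\ref{thm:coeff}.

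For each $s\ge1$ there are $2^{s-1}$ subgroups $P$, and each has $\dim\mathfrak n_P\le2gs$. By \eqref{eq:size} we have $|\chi_{g-s}|\le(C/g)^{gs}|\chi_g|$. So the boundary contributes at most
\[
\sum_{s=1}^g(C/g)^{gs}\,|\chi_g|\dim V_\lambda
\]
in absolute value. The theorem follows.
\end{proof}

\begin{cor}
Let $g\to\infty$.
\begin{enumerate}
\item We have $\dim IH^{\bd}(\overline{\cA}_g,\C)\ge(2+o(1))\,|\chi_g|/(\bd+1)$.
\item Let $\lambda_1>\dots>\lambda_g>0$ with $|\lambda|$ even. The total multiplicity in the discrete spectrum of $L^2(\Sp_{2g}(\Z)\backslash\Sp_{2g}(\R))$ of the discrete series with the infinitesimal character of $V_\lambda$ is asymptotic to $2|\chi_g|\dim V_\lambda$, uniformly in $\lambda$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:IH}, the dimensions of the groups $IH^i(\overline{\cA}_g,\C)$ with $i\equiv\bd\pmod2$ add up to at least $(2+o(1))|\chi_g|$. There are at most $\bd+1$ of these groups, and by hard Lefschetz the middle one is the largest. This proves (1).

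Intersection cohomology agrees with $L^2$-cohomology by \cite{Lo88,SS90}. For a regular highest weight, the Euler characteristic of the latter is $(-1)^{\bd}$ times the multiplicity in (2); see \cite[Section 6]{Ar89}. So (2) also follows from Theorem~\ref{thm:IH}.
\end{proof}

\begin{thebibliography}{BKLPR}

\bibitem[Ar89]{Ar89} J. Arthur, \emph{The $L^2$-Lefschetz numbers of Hecke operators}, Invent. Math. \textbf{97} (1989), 257--290.

\bibitem[Ba90]{Ba90} Etsuko Bannai, \emph{Positive definite unimodular lattices with trivial automorphism groups}, Mem. Amer. Math. Soc. \textbf{85} (1990), no. 429.

\bibitem[BKLPR]{BKLPR} M. Bhargava, D. Kane, H. W. Lenstra, B. Poonen and E. Rains, \emph{Modeling the distribution of ranks, Selmer groups, and Shafarevich--Tate groups of elliptic curves}, Camb. J. Math. \textbf{3} (2015), 275--321.

\bibitem[BV23]{BV23} M. Borinsky and K. Vogtmann, \emph{The Euler characteristic of the moduli space of graphs}, Adv. Math. \textbf{432} (2023), 109290.

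\bibitem[BCGP]{BCGP} F. Brown, M. Chan, S. Galatius and S. Payne, \emph{Hopf algebras in the cohomology of $\cA_g$, $\GL_n(\Z)$, and $\mathrm{SL}_n(\Z)$}, arXiv:2405.11528.

\bibitem[Br82]{Br82} K. S. Brown, \emph{Complete Euler characteristics and fixed-point theory}, J. Pure Appl. Algebra \textbf{24} (1982), 103--121.

\bibitem[GHM94]{GHM94} M. Goresky, G. Harder and R. MacPherson, \emph{Weighted cohomology}, Invent. Math. \textbf{116} (1994), 139--213.

\bibitem[Ha71]{Ha71} G. Harder, \emph{A Gauss--Bonnet formula for discrete arithmetically defined groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{4} (1971), 409--455.

\bibitem[HZ86]{HZ86} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. \textbf{85} (1986), 457--485.

\bibitem[Ho05]{Ho05} I. Horozov, \emph{Euler characteristics of arithmetic groups}, Math. Res. Lett. \textbf{12} (2005), 275--291.

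\bibitem[HT18]{HT18} K. Hulek and O. Tommasi, \emph{The topology of $\cA_g$ and its compactifications}, with an appendix by O. Ta\"{\i}bi, in: Geometry of Moduli, Abel Symp. \textbf{14}, Springer, 2018, 135--193.

\bibitem[Lo88]{Lo88} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. \textbf{67} (1988), 3--20.

\bibitem[SS90]{SS90} L. Saper and M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. (2) \textbf{132} (1990), 1--69.

\bibitem[Se71]{Se71} J.-P. Serre, \emph{Cohomologie des groupes discrets}, in: Prospects in Mathematics, Ann. of Math. Studies \textbf{70}, Princeton, 1971, 77--169.

\bibitem[ST16]{ST16} S. W. Shin and N. Templier, \emph{Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, Invent. Math. \textbf{203} (2016), 1--177.

\bibitem[Ta17]{Ta17} O. Ta\"{\i}bi, \emph{Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{50} (2017), 269--344.

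\bibitem[We82]{We82} A. Weil, \emph{Adeles and algebraic groups}, Progress in Mathematics \textbf{23}, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
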